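\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\LL}{\mathfrak L}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\pol}{\operatorname{pol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SCS}{S^{\mathrm{CS}}}
\newcommand{\SM}{S^{\mathrm{Morse}}}

\begin{document}

\title{Quantum Morse homotopy and the Chern--Simons master equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abouzaid, Mescher and Mazuir obtained homotopy associative structures on Morse cochains by counting perturbed gradient trees. We carry out the quantization of this construction, in which trees are replaced by graphs with loops. For a closed oriented manifold of odd dimension and a local system of quadratic Lie algebras over a commutative ring, we prove that counts of perturbed gradient graphs determine a solution of the quantum master equation, whose gauge class is independent of the Morse function and of the perturbations. For graphs with at most $m$ vertices, it suffices that $(3m)!$ be invertible and that the twisted cohomology be free. Over the complex numbers, we identify this solution with the Chern--Simons effective action. This establishes the correspondence between Morse homotopy and Chern--Simons perturbation theory proposed by Fukaya, in its perturbed form, to all loop orders and at every flat connection, acyclic or not. It also extends Chern--Simons perturbation theory to positive characteristic.
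\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part*{Introduction}

\paragraph{\textit{\textbf{From trees to graphs}}} --- The Morse cochains of a function on a closed oriented manifold $M$ carry an $A_\infty$-structure which counts trees of gradient trajectories, perturbed near their vertices. It was constructed by Abouzaid~\cite{Abo11} and Mescher~\cite{Mes18}. Mazuir~\cite{MazI,MazII} refined it to an $\Omega BAs$-structure with integer coefficients, and built the morphisms and higher morphisms that compare different choices. These results belong to the classical half of a program of Fukaya~\cite{Fuk96,Fuk97}. The other half is the quantization of Morse homotopy: one should also count graphs with loops, and the counts should be the terms of perturbative Chern--Simons theory.

At a flat connection with adjoint bundle $\g$, this theory is a formal function $\SCS$ on $H=H^*(M;\g)$, defined by integrals over configuration spaces. It solves the quantum master equation and is well defined up to gauge equivalence~\cite{CM10,Iac08}. Its tree part records the Massey products on $H$, and its loop part is their quantum correction. The program therefore asks for a solution of the master equation made of counts of gradient graphs, and for its comparison with $\SCS$. We provide both. As at tree level, the construction does not need real coefficients.

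\medskip
\paragraph{\textit{\textbf{Outline of the paper and main results}}} --- Let $M$ be closed, connected and oriented, of odd dimension $d\geqslant3$. We equip it with a framing if $d=3$, and with a nowhere vanishing vector field if $d>3$. Both always exist. Let $\g$ be a local system of quadratic Lie algebras over a commutative ring $K$. We fix $m\geqslant1$, set $N=3m$, and assume that $N!$ is invertible in $K$ and that $H$ is a free $K$-module. For instance, $K$ can be any field of characteristic $0$ or greater than $N$, and $\g$ is then arbitrary.

A \emph{colored graph} $\Gamma$ is a trivalent graph with legs and directed edges, whose half-edges carry distinct colors in $\{1,\dots,N\}$. Loops and multiple edges are allowed. To each color $i$ we attach a perturbation $b_i$ of the gradient flow and a variable $t_i$ with $t_i^2=0$. Given a Morse function $f$, we define in Section~\ref{s:morse} the moduli spaces $\G_\Gamma(b)$ of perturbed gradient graphs. Their legs are asymptotic to Morse cocycles, so that the weighted count $\#\G_\Gamma(b)$ is a polynomial function on $H$. We set
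\begin{equation}\label{e:count}
S^b=\sum_{\Gamma\text{ connected}}\hbar^{\ell(\Gamma)-1}\,2^{-e(\Gamma)}\,t_\Gamma\;\#\G_\Gamma(b),
\end{equation}
where $\ell(\Gamma)$ is the first Betti number, $e(\Gamma)$ the number of edges, and $t_\Gamma$ the product of the $t_i$ over the colors of $\Gamma$.

\begin{theorem}\label{t:qme}
For $b$ in an open set of full measure, the $0$-dimensional moduli spaces of perturbed gradient graphs are finite and transversely cut out, and $S^b$ solves the quantum master equation.
\end{theorem}

The colors serve to achieve transversality, and they can be removed. The \emph{polarization} of an uncolored function multiplies its $n$-vertex term by $(t_1+\dots+t_N)^{3n}$.

\begin{theorem}\label{t:inv}
There is a solution $\SM$ of the quantum master equation to order $m$, with coefficients in $K$ and unique up to gauge equivalence, whose polarization is gauge equivalent to $S^b$. Its gauge class depends only on $M$, on $\g$, and on the homotopy class of the framing or vector field.
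\end{theorem}

\begin{theorem}\label{t:cs}
Let $K=\C$. For every $m$, the solution $\SM$ is gauge equivalent to the Chern--Simons effective action $\SCS$ to order $m$. For a suitable propagator, the polarization of $\SCS$ is moreover equal to the expected value of $S^b$, the perturbations $b_i$ being drawn independently at random.
\end{theorem}

Part~\ref{p:alg} contains the algebra, including the descent statement that removes the colors. Part~\ref{p:geo} proves the three theorems. In Part~\ref{p:fur} we pass to infinite order, and we deduce that at any flat connection the Chern--Simons action has an integral form, whose reduction modulo an ideal depends only on the reduction of the connection.

\medskip
\paragraph{\textit{\textbf{Earlier work}}} --- Fukaya~\cite{Fuk96} treated two loops, for the difference of two acyclic connections on a $3$-manifold. Watanabe extended the construction to all loop orders for the trivial connection on a homology sphere~\cite{Wat18}, and to abelian coefficients when $b_1=1$~\cite{Wat16}. Shimizu identified the first of these invariants with the Kontsevich--Kuperberg--Thurston invariant~\cite{Shi16}, and gave a Morse description of the two-loop $SU(2)$ term at a nontrivial connection~\cite{Shi23}. These works concern graphs without legs, and no master equation occurs in them. Graph flows also define operations on cohomology~\cite{CN12}, which do not involve the collapse of loops. On the analytic side, the acyclic theory is due to Axelrod--Singer~\cite{AS94}, Kontsevich~\cite{Kon94} and Bott--Cattaneo~\cite{BC99,CS21}. The non-acyclic theory is due to Cattaneo--Mnev~\cite{CM10} and Iacovino~\cite{Iac08}; see~\cite{MW25} for recent developments.

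We use several ideas from these sources. The cancellation of hidden faces by a reflection is Kontsevich's. Using distinct propagators on distinct edges, and changing them one at a time, goes back to Kuperberg--Thurston~\cite{KT99} and Lescop~\cite{Les20}. The space of gradient trajectories is used as a propagator in~\cite{Fuk96,HL01,Wat18}, and perturbing near the vertices is Abouzaid's device. What we add is the square-zero formalism with its descent to uncolored solutions, a perturbation of the short edges which avoids the critical points, and an averaging argument which turns counts into Feynman integrals. Our graphs are perturbed, and we make no claim about the unperturbed counts of~\cite{Fuk96}.

\part{Algebra}\label{p:alg}

\section{The quantum master equation}

This section introduces the differential graded Lie algebra in which both the counts and the integrals take their values. Our conventions are arranged so that every sign in the paper follows from the Koszul rule.

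\subsection{Coefficients}
The local system $\g$ consists of free $K$-modules of finite rank. It has a parallel Lie bracket and a parallel pairing which is symmetric, invariant and perfect. We place $\g$ in degree $-1$, so that it generates the exterior algebra $\Lambda\g$. Define $Y:\Lambda\g\to K$ by $Y(x_1x_2x_3)=\langle[x_1,x_2],x_3\rangle$ on $\Lambda^3\g$, and by zero elsewhere.

On $M^n$ we take coefficients in the graded tensor product of $n$ copies of $\Lambda\g$, and $Y_v$ denotes $Y$ applied to the $v$-th copy. If $\omega$ lives on $M$ or on $M\times M$, we write $\omega(v)$ or $\omega(v,w)$ for its pullback by the corresponding projection. \emph{Degree} means total degree. The degree of a form in the usual sense will be called its \emph{codimension}.

Let $T$ exchange the factors of $M\times M$, and put $\Sym=(1+T)/2$. The Casimir tensor $c\in\g\otimes\g$ is a symmetric tensor of odd elements, so $Tc=-c$. Let $\delta$ be the diagonal with coefficient $c$. Since $d$ is odd, $T$ reverses the coorientation of the diagonal, and $T\delta=\delta$.

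\begin{lemma}\label{l:jacobi}
Let $\nabla:\Lambda\g\to\Lambda\g\otimes\Lambda\g$ be the algebra morphism with $\nabla x=x\otimes1+1\otimes x$ for $x\in\g$. Then $(Y\otimes Y)(c\cdot\nabla\omega)=0$ for every $\omega\in\Lambda\g$.
\end{lemma}

\begin{proof}
Only $\omega=x_1x_2x_3x_4$ can contribute. It gives a multiple of
\[\langle[x_1,x_2],[x_3,x_4]\rangle-\langle[x_1,x_3],[x_2,x_4]\rangle+\langle[x_1,x_4],[x_2,x_3]\rangle,\]
which vanishes by invariance of the pairing and the Jacobi identity.
\end{proof}

\subsection{The Batalin--Vilkovisky operator}
Choose a basis $e_k$ of $H$, with $e_k\in H^{p_k}(M;\g)$. Let $\mathcal O$ be the free graded commutative algebra on variables $z^k$ of degree $1-p_k$. The element $e=\sum z^ke_k$ has degree $0$. Since the class $[\delta]\in H\otimes H$ is $T$-invariant, there is a unique homogeneous second order operator $\Delta$ on $\mathcal O$, with constant coefficients, such that
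\[\Delta\big(e(1)e(2)\big)=[\delta].\]
It is odd, so $\Delta^2=0$. By Poincar\'e duality the tensor $[\delta]$ is nondegenerate. Hence
\begin{equation}\label{e:nondeg}
\text{every element of $H\otimes H$ equals $\Delta\big(\gamma(1)e(2)\big)$ for some $\gamma\in\mathcal O\otimes H$ linear in $z$.}
\end{equation}
Let $\hbar$ be a variable of degree $3-d$. The operator $D=\hbar\Delta$ has degree $1$, and we set
\[[F,G]=D(FG)-(DF)G-(-1)^{|F|}F\,DG.\]

\subsection{Solutions and gauge equivalence}
For $n\geqslant1$, let $\LL_n$ be spanned by the products of $\hbar^{\ell-1}$, $\ell\geqslant0$, with a monomial of length $k$ in $z$, where $2\ell-2+k=n$. The \emph{weight} $n$ is the number of vertices of a connected trivalent graph with first Betti number $\ell$ and $k$ legs. The operator $D$ preserves weights and the bracket adds them. Up to a shift of degrees, $\LL=\prod_n\LL_n$ is thus a differential graded Lie algebra. We write $\LL_{\leqslant m}$ for its quotient by the weights greater than $m$.

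\begin{definition}
A \emph{solution of the quantum master equation} is an element $S\in\LL$ of degree $0$ with $DS+\frac12[S,S]=0$. A solution \emph{to order $m$} is such an element of $\LL_{\leqslant m}$.
\end{definition}

Put $D_SR=DR+[S,R]$. Whenever the exponential is defined, the equation reads $De^S=0$, and it implies $D(Re^S)=(D_SR)e^S$. The elements of degree $-1$ of $\LL_{\leqslant m}$ form a nilpotent Lie algebra. The corresponding \emph{gauge group} acts on solutions by
\begin{equation}\label{e:gauge}
e^R\cdot S=S+\sum_{k\geqslant0}\frac1{(k+1)!}\,\mathrm{ad}_R^k(D_SR),\qquad \mathrm{ad}_R=[\,\cdot\,,R].
\end{equation}
Only primes at most $m$ occur in the denominators of this formula and of the Campbell--Hausdorff formula. The operator applied to $D_SR$ in \eqref{e:gauge} is invertible, so the stabilizer of $S$ is $\{e^R:D_SR=0\}$.

\section{Colors and descent}

Let $A=K[t_1,\dots,t_N]/(t_1^2,\dots,t_N^2)$, with the $t_i$ in degree $0$. Let $A^k$ be its part of polynomial degree $k$, and put $t=t_1+\dots+t_N$. Solutions and gauge equivalence are defined as above in
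\[\LL^N=\bigoplus_{n=1}^m\LL_n\otimes A^{3n}.\]
If $R\in\LL^N$ is divisible by some $t_i$, then \eqref{e:gauge} reduces to $e^R\cdot S=S+D_SR$.

The symmetric group $\Sy$ on $N$ letters acts on $\LL^N$. As $N!$ is invertible, the \emph{polarization}
\[\pol:\LL_{\leqslant m}\longrightarrow\LL^N,\qquad\sum S_n\longmapsto\sum t^{3n}S_n,\]
is an isomorphism of differential graded Lie algebras onto the invariants.

\begin{proposition}\label{p:descent}
Polarization induces a bijection from the gauge classes of solutions to order $m$ onto the $\Sy$-invariant gauge classes of solutions in $\LL^N$.
\end{proposition}

\begin{proof}
Let $G$ be the gauge group of $\LL^N$ and $G_S$ the stabilizer of a solution $S$. The weight gives finite central filtrations of $G$ and of $G_S=\exp(\ker D_S)$, whose quotients are $K$-modules. Multiplication by $N!$ is bijective on these quotients, so they have no $\Sy$-cohomology in positive degrees, for any action. By induction along the filtration, an extension of $\Sy$ by $G$ or $G_S$ which preserves the filtration splits, and any two splittings are conjugate under the kernel.

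Suppose that the class of $S$ is invariant. The stabilizer of $S$ in $G\rtimes\Sy$ is then an extension of $\Sy$ by $G_S$. A splitting is conjugate to $\Sy$ in $G\rtimes\Sy$ by an element of $G$. Hence some gauge transform of $S$ is invariant, which proves surjectivity.

Suppose now that $S$ and $gS$ are both invariant. Then $\Sy$ and $g^{-1}\Sy g$ are two splittings of the same extension, so they are conjugate under $G_S$. Thus there is $h\in G_S$ such that $gh$ commutes with $\Sy$. The element $gh$ lies in the gauge group of $\LL_{\leqslant m}$ and sends $S$ to $gS$, which proves injectivity.
\end{proof}

\part{Geometry}\label{p:geo}

\section{Feynman rules for forms and for chains}\label{s:feynman}

The same diagrammatic argument will be needed for differential forms, when $K=\C$, and for chains, over any $K$. We present it once for both. The differential is written $\partial$ in both cases.

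\subsection{Configuration spaces}
Let $C_n$ be the Axelrod--Singer compactification of the space of $n$ distinct points of $M$. We use the following facts from~\cite{AS94}. The space $C_n$ is a compact manifold with corners, with smooth maps to $M^n$ and, for each pair of points, to $C_2$. The space $C_2$ is the real blow-up of $M\times M$ along the diagonal, and its boundary is the sphere bundle $q:SM\to M$. The open faces $F_I$ of codimension one are indexed by the subsets $I\subset\{1,\dots,n\}$ with $|I|\geqslant2$. The face $F_I$ fibers over the space of configurations in which $I$ is merged into one point $x$. Its fiber is the space of injective families $(y_v)_{v\in I}$ in $T_xM$ modulo translations and dilations, of dimension $d|I|-d-1$. We call \emph{basic} whatever is pulled back from the base.

For $u,v,w\in I$ with $v\neq u,w$, the \emph{reflection} $y_v\mapsto y_u+y_w-y_v$ is an involution of $F_I$. It is defined away from the \emph{exceptional submanifolds} $y_u+y_w-y_v=y_{v'}$, $v'\neq v$, which have codimension $d$. It reverses the orientation because $d$ is odd.

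\subsection{Chains}
A \emph{cell} in a closed oriented manifold $\Sigma$ is a smooth map $F:X\to\Sigma$ from a compact oriented manifold with corners, together with a parallel section of the pullback of the coefficients. Its codimension is $\dim\Sigma-\dim X$. We take $K$-linear combinations of cells modulo isomorphism, reversal of orientation, and additivity in $X$ and in the section. The boundary, exterior products and intersection numbers of cells are given the signs that they have for currents of integration. We have $\partial^2=0$, since a double boundary has an orientation-reversing involution and $2$ is invertible.

A cell is \emph{thin} if $dF$ is nowhere injective. Adapting~\cite{Lip14}, we define \emph{chains} by dividing out the thin cells and their boundaries. Exterior products descend to chains. So does the trace $\Tr$ of a chain under a smooth family of diffeomorphisms parametrized by $[0,1]$. It is an odd operation, normalized so that $\partial\Tr+\Tr\partial$ is the difference of the two ends.

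A \emph{short cell} is a cell $[0,1]\times X'\to M\times M$ with a smooth lift to $C_2$, such that the face $\{0\}\times X'$ is the preimage of $SM$ and the lift is transverse to $SM$. We require its coefficient along this face to be a multiple of $c$. When a short cell is regarded in $C_2$, this face is omitted from its boundary $\partial$ and is called its restriction to $SM$. All other cells are called \emph{ordinary}.

\subsection{Fields, kernels and systems}
A \emph{field} is a linear function of $z$ with values in the forms or chains on $M$ with coefficients in $\g$.

For forms, a \emph{kernel} is a smooth $T$-invariant form $P$ on $C_2$, with coefficients in $\g\boxtimes\g$, such that
\begin{equation}\label{e:bdry}
P|_{SM}=\eta\,c+q^*\xi.
\end{equation}
Here $\eta$ is a scalar form which is odd under the antipodal map, and $\xi$ is a form on $M$ with values in antisymmetric tensors. For chains, a kernel is the sum of a $T$-invariant chain of ordinary cells and a $T$-invariant combination of short cells. It also satisfies \eqref{e:bdry}: the short cells give $\eta$, and the restriction of the ordinary part to the diagonal gives $\xi$. In both cases, \emph{if $d=3$ we require $\eta$ to be pulled back from $S^2$ by the framing}.

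Let $L$ be one half of the image of $\xi$ under the product $\g\otimes\g\to\Lambda^2\g$. By antisymmetry of $\xi$,
\begin{equation}\label{e:tadpole}
\nabla L=L\otimes1+1\otimes L+\xi.
\end{equation}

\begin{definition}
A \emph{system} consists of a field $a$ of degree $0$ with coefficients in $A^1$ and a kernel $P$ of degree $d-3$ with coefficients in $A^2$, such that
\[\partial a=0,\qquad\partial P=-\Delta\big(a(1)a(2)\big)\quad\text{on }C_2.\]
Two systems $(a,P)$ and $(a',P')$ are \emph{homologous} if there are a field $\beta$ of degree $-1$ and a kernel $E$ of degree $d-4$, with coefficients in $A^1$ and $A^2$, such that
\begin{equation}\label{e:homol}
a'=a+\partial\beta,\qquad P'=P+\partial E+\Delta\big(\beta(1)\bar a(2)+\bar a(1)\beta(2)\big),\qquad\bar a=\tfrac12(a+a').
\end{equation}
\end{definition}

Let $\langle\omega\rangle_n$ be the integral of $Y_1\cdots Y_n\omega$ over $C_n$, with the sign for which $\langle\omega_1(1)\cdots\omega_n(n)\rangle_n=\prod\langle\omega_v\rangle_1$. Since $Y$ and $\int_M$ are both odd, this functional is even and invariant under permutations of the points. Given a field and a kernel, set
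\begin{equation}\label{e:Z}
W=\sum_va(v)+\hbar\sum_{v<w}P(v,w)+\hbar\sum_vL(v),\qquad Z=\sum_{n\geqslant0}\frac{\hbar^{-n}}{n!}\langle e^W\rangle_n.
\end{equation}
Expanding the exponential writes $Z$ as a sum over trivalent graphs, with $a$ on the legs, $L$ on the loops and $P$ on the other edges. The contribution of a graph is the product of those of its components. Hence the \emph{action} $S=\log Z$ is the sum over connected graphs, and lies in $\LL^N$.

\subsection{Integrals of chains}\label{ss:genpos}
For chains, the integral is an intersection number. A \emph{decorated graph} is a trivalent graph with $n$ vertices and a cell on each leg and edge, such that no color is used twice and no loop carries a short cell. Let $X$ be the product of the domains of these cells. Let $\Pi$ be the product of one copy of $M$ for each leg, of $M\times M$ for each ordinary edge, and of $C_2$ for each short edge. The moduli space of the decorated graph is the compact space
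\[\G=C_n\times_\Pi X.\]
Its expected dimension is $dn$ minus the sum of the codimensions of the cells. When this number is zero, the integral counts the points of $\G$. Each point is weighted by its intersection sign and by $Y_1\cdots Y_n$ of the product of the coefficients.

A finite family of colored cells is in \emph{general position} if the following holds for every decorated graph. Each stratum of $C_n$ and each exceptional submanifold is transverse to each stratum of $X$, inside the stratum of $\Pi$ to which they both map. In any argument below, this condition refers to all the cells that occur, including the thin cells that witness an equality.

In general position, each unit of codimension in $C_n$, and each face of a cell other than the restriction of a short cell to $SM$, lowers the dimension by one. A $0$-dimensional moduli space is thus finite and lies in the top strata. In particular, its vertices are distinct even when they belong to different components, so the factorization over components holds for chains.

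\begin{lemma}\label{l:rules}
The following rules hold for forms, and for chains in general position.
\begin{enumerate}[label=(\roman*)]
\item For a product $\omega$ of fields and kernels, $\langle\partial\omega\rangle_n=\sum_I\pm\int_{F_I}Y_1\cdots Y_n\omega$.
\item An integral over $F_I$ vanishes if some of its factors are pulled back from a manifold whose dimension is less than the sum of their codimensions.
\item An integral over $F_I$ vanishes if its integrand is invariant under a reflection.
\end{enumerate}
Thin cells and their boundaries contribute nothing to $\langle\,\cdot\,\rangle_n$.
\end{lemma}

\begin{proof}
For forms these rules are clear, so consider chains. Near the restriction of a short cell to $SM$, the equation in the direction normal to $SM$ determines the coordinate in $[0,1]$ as a smooth function of the other variables. These faces therefore create no additional corners. A $1$-dimensional moduli space is then a compact manifold with boundary, on which the weight is locally constant. Its boundary points lie either on a face of one cell or on some $F_I$. Counting them gives (i).

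At a transverse solution the conormal spaces of the factors are linearly independent, which gives (ii). The solutions on $F_I$ avoid the exceptional submanifolds. The reflection therefore shows that the count in (iii) equals its opposite.

A vector in the kernel of $dF$ is tangent to the moduli space, so a thin cell has no isolated transverse solution, in $C_n$ or on a face. The claim for the boundary of a thin cell follows from (i).
\end{proof}

\subsection{Vanishing of the boundary terms}
Let $\varepsilon$ be an extra variable of degree $1$, with $\varepsilon^2=0$.

\begin{proposition}\label{p:faces}
Let $a$ be a field of degree $0$ and $P$ a kernel of degree $d-3$, with coefficients in $A^1[\varepsilon]$ and $A^2[\varepsilon]$. Then $\langle\partial e^W\rangle_n=0$.
\end{proposition}

\begin{proof}
We show that the integral over each face $F_I$ vanishes. On this face,
\[W=\hbar\sum_{v<w\text{ in }I}\eta(v,w)\,c(v,w)+W',\]
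where $W'$ is basic and $\eta(v,w)$ is the pullback of $\eta$ by the direction of $y_w-y_v$. The factors $\eta(v,w)$ have even degree, and $\eta(w,v)=-\eta(v,w)$. Expand the exponential of the first sum. Its terms are indexed by the multigraphs $\gamma$ on $I$ without loops. Because of the maps $Y_v$, only those with all valences at most $3$ contribute. Write $\eta_\gamma$ for the product of the $\eta$'s over the edges of $\gamma$.

\emph{A single edge.} Suppose that $I=\{v,w\}$ and that $\gamma$ has one edge. By \eqref{e:tadpole}, $W'$ is obtained by applying $\nabla$ at the merged point. The same is true of $e^{W'}$, and the integrand vanishes by Lemma~\ref{l:jacobi}.

\emph{A vertex of valence $0$ or $1$.} Suppose that we are not in the previous case. If $|I|=2$, then $\gamma$ has no edge and the integrand is basic. If $|I|\geqslant3$, forget the vertex in question, keeping the direction of its edge if it has one. This lowers the dimension of the fiber by $d$ or by $1$, and the integrand is pulled back from the resulting space. In both cases Lemma~\ref{l:rules}(ii) applies.

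\emph{A vertex $v$ of valence $2$.} Let $u$ and $w$ be its neighbours, possibly equal. The reflection at $v$ exchanges $y_v-y_u$ and $y_w-y_v$. It therefore preserves $\eta(u,v)\eta(v,w)$, and it fixes all the other factors. Lemma~\ref{l:rules}(iii) applies.

\emph{All valences equal to $3$.} Then $|I|=2k$ and $\gamma$ has $3k$ edges. As $\varepsilon$ occurs at most once, $\eta_\gamma$ has codimension at least $3k(d-1)-1$. It is pulled back from the bundle of infinitesimal configurations over $M$, which has dimension $2kd-1$. If $d>3$, this dimension is too small by at least $k(d-3)$. If $d=3$, the framing shows that $\eta_\gamma$ is pulled back from a single fiber, of dimension $6k-4<6k-1$. We conclude by Lemma~\ref{l:rules}(ii).
\end{proof}

\subsection{The master equation}

\begin{proposition}\label{p:main}
For forms, and for chains in general position, the action of a system solves the quantum master equation. Homologous systems have gauge equivalent actions.
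\end{proposition}

\begin{proof}
Restricting the equation for $P$ to $SM$ gives $\partial L=-\frac12\Delta(a\cdot a)$. Since $a$ is linear in $z$, we have $DW=0$ and
\[\partial W=-\hbar\sum_{v<w}\Delta\big(a(v)a(w)\big)-\frac\hbar2\sum_v\Delta\big(a(v)a(v)\big)=-\frac12[W,W].\]
Hence $(\partial+D)e^W=0$. Proposition~\ref{p:faces} gives $DZ=0$, which is the first claim.

For the second claim, suppose first that $\beta$ and $E$ are divisible by a single $t_i$. We may then replace $\bar a$ by $a$ in \eqref{e:homol}. Let $\rho$ be formed from $(\beta,E)$ in the same way as $W$ is formed from $(a,P)$. Equations \eqref{e:homol} say that $W'=W+\partial\rho+[W,\rho]$. As $t_i^2=0$,
\[e^{W'}-e^W=(\partial\rho+[W,\rho])\,e^W=(\partial+D)(\rho\,e^W).\]
The coefficient of $\varepsilon$ in Proposition~\ref{p:faces}, applied to $(a+\varepsilon\beta,P+\varepsilon E)$, gives $\langle\partial(\rho e^W)\rangle_n=0$. On the other hand, $\sum_n\hbar^{-n}\langle\rho e^W\rangle_n/n!=RZ$. Here $R\in\LL^N$ is the sum over the connected graphs with one leg or edge marked by $\beta$ or $E$. It has degree $-1$ and is divisible by $t_i$. Therefore
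\[Z'=Z+D(RZ)=(1+D_SR)Z,\]
that is, $S'=S+D_SR=e^R\cdot S$.

In general, write $\beta=\sum\beta_i$ with $\beta_i$ divisible by $t_i$. Apply the preceding case to $(\beta_1,0),\dots,(\beta_N,0)$ in turn. Each step produces a system. The last one has field $a'$, and its kernel is
\[P+\Delta\big(\beta(1)\bar a(2)+\bar a(1)\beta(2)\big)-\partial E',\qquad E'=\frac12\sum_{j<i}\Delta\big(\beta_j(1)\beta_i(2)-\beta_i(1)\beta_j(2)\big).\]
This kernel is $P'-\partial(E+E')$. Write $E+E'$ as a sum of kernels each divisible by some $t_i$, and apply the preceding case again with $\beta=0$.
\end{proof}

\section{Perturbed gradient graphs}\label{s:morse}

We now build a system of chains from a Morse function, and prove Theorems~\ref{t:qme} and~\ref{t:inv}.

\subsection{Spaces of trajectories}
Let $f$ be a Morse function on a closed oriented manifold $\Sigma$. Choose a Morse--Smale metric which is Euclidean in Morse coordinates near the critical points. We write $W^U(p)$ and $W^S(p)$ for the unstable and stable manifolds of $-\nabla f$, and $\mathcal T\cong[0,\infty)\times\Sigma$ for the space of trajectories of finite length.

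We use the following result of Wehrheim~\cite[Theorem~2.3, Remark~2.4]{Weh12}. Adding broken trajectories compactifies these spaces to manifolds with corners $\overline W^U(p)$, $\overline W^S(p)$ and $\overline{\mathcal T}$, with smooth evaluation maps at the finite ends. The faces are the products given by one breaking, together with the trajectories of length zero. In particular, the faces of $\overline{\mathcal T}$ are $\Sigma$ and the products $\overline W^S(p)\times\overline W^U(p)$.

Coefficients extend over these spaces by parallel transport. A face of $\overline W^U(p)$ is thin unless the first trajectory lies in a $0$-dimensional moduli space. The cells $\overline W^U(p)$ therefore span a subcomplex $\U$ of the chains, which is the Morse cochain complex of $f$ with local coefficients.

Intersection with generic smooth singular simplices assigns a cohomology class to every cycle, compatibly with exterior products. It is injective on $\U$ at the level of cochains, and induces the usual isomorphism from Morse cohomology to the cohomology of $\Sigma$; see~\cite{Hut08}.

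\begin{lemma}\label{l:flow}
Every cycle $\sigma$ can be written $\sigma=u+\partial\nu$, with $u$ a cocycle of $\U$. In particular, a cycle whose class is zero is a boundary.
\end{lemma}

\begin{proof}
Choose an isotopy $\chi$ which makes all strata of the cells involved transverse to the stable manifolds. Its trace is a homology from $\sigma$ to $\chi\sigma$. For a cell $X$ of $\chi\sigma$, form the fiber product of $X$ with $\overline{\mathcal T}$ at the starting point, and map it to $\Sigma$ by the end point. We call this cell the flow-out of $X$. Its faces are $X$ itself, the flow-outs of the faces of $X$, and the cells
\[\big(X\times_\Sigma\overline W^S(p)\big)\times\overline W^U(p).\]
The latter are thin unless the first factor is a finite set, in which case they lie in $\U$. If $X$ is thin, then so is its flow-out, and these finite sets are empty. Hence the flow-out of $\partial(\chi\sigma)=0$ vanishes as a chain. Up to signs, $\nu$ is the sum of the trace and of the flow-out of $\chi\sigma$.
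\end{proof}

\subsection{The Morse propagator}
A \emph{chain propagator} is a pair $(\alpha,Q)$, where $\alpha$ is a closed field of class $e$, and $Q$ is a $T$-invariant chain on $M\times M$ with
\[\partial Q=\delta-\Delta\big(\alpha(1)\alpha(2)\big).\]
We construct one from $f$. Let $\U$ and $\U^-$ be the Morse complexes of $f$ and $-f$ on $M$, with coefficients in $\g$. Choose a closed field $\alpha^-$ of class $e$ with values in $\U^-$. Lemma~\ref{l:flow} gives $\alpha^-=\alpha+\partial\nu$, where $\alpha$ takes its values in $\U$.

Let $\Theta$ be the cell $\overline{\mathcal T}\to M\times M$ with coefficient $c$, transported along the trajectories. We orient it so that $\partial\Theta=\delta-\theta$, with $\theta\in\U^-\otimes\U$. The cocycles $\theta$ and $\Delta(\alpha^-(1)\alpha(2))$ both have class $[\delta]$. Since $H$ is free, the cohomology of $\U^-\otimes\U$ is $H\otimes H$. Hence
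\[\theta-\Delta\big(\alpha^-(1)\alpha(2)\big)=\partial h\qquad\text{for some }h\in\U^-\otimes\U.\]
When $H=0$, this $h$ is Fukaya's combinatorial propagator. Set
\begin{equation}\label{e:Q}
Q_0=\Theta+h-\Delta\big(\nu(1)\alpha(2)\big),\qquad Q=\Sym Q_0.
\end{equation}
As $\partial$ and $\Delta$ anticommute, $\partial Q_0=\delta-\Delta(\alpha(1)\alpha(2))$. Thus $(\alpha,Q)$ is a chain propagator.

\begin{lemma}\label{l:unique}
Any two chain propagators $(\alpha,Q)$ and $(\alpha',Q')$ are related by equations \eqref{e:homol}, with uncolored chains $\beta$ on $M$ and $E$ on $M\times M$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:flow} we have $\alpha'-\alpha=\partial\beta$. The chain
\begin{equation}\label{e:Omega}
\Omega=Q'-Q-\Delta\big(\beta(1)\bar\alpha(2)+\bar\alpha(1)\beta(2)\big)
\end{equation}
is then a $T$-invariant cycle. By \eqref{e:nondeg}, there is a closed field $\gamma$ such that $\Delta(\gamma(1)\bar\alpha(2))$ has class $[\Omega]/2$. Replacing $\beta$ by $\beta+\gamma$ makes $[\Omega]$ vanish. Lemma~\ref{l:flow} on $M\times M$ now gives $\Omega=\partial E$, and we replace $E$ by $\Sym E$.
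\end{proof}

\subsection{Perturbation data}
Choose vector fields $V_1,\dots,V_r$ which span every tangent space, and let $V_0$ be the given nowhere vanishing field. If $d=3$, we take for $V_1,V_2,V_3$ the framing, and for $V_0$ a positive constant multiple of $V_1$. Rescale $V_0$ so that its flow $\tau^l$ has no periodic orbit of period at most $1$.

For $b\in\mathbb R^r$, let $\psi_b^l$ be the flow of $V_b=\sum b^kV_k$, and put $\psi_b=\psi_b^1$. It acts on chains, the coefficients being transported along the flow. Define the cell
\[G_{b,b'}:[0,1]\times M\longrightarrow M\times M,\qquad(l,x)\longmapsto\big(\psi_b^l(x),\,\psi_{b'}^l\tau^l(x)\big).\]
Its coefficient is transported from $c$, and it is oriented so that the face $l=0$ contributes $+\delta$ to its boundary.

\begin{lemma}\label{l:subm}
There is an open ball $B\subset\mathbb R^r$ centered at $0$ with the following properties.
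\begin{enumerate}[label=(\roman*)]
\item For every $x$, the map $B\to M$, $b\mapsto\psi_b(x)$, is a submersion.
\item For $b,b'\in B$, the cell $G_{b,b'}$ is short. Its restriction to $SM$ is the section defined by $V_0+V_{b'}-V_b$.
\item The lifted map $B\times B\times[0,1]\times M\to C_2$ is a submersion. So are its restriction to $l=1$, and its restriction to $l=0$ as a map to $SM$.
\end{enumerate}
\end{lemma}

\begin{proof}
In local coordinates, the difference of the two components of $G_{b,b'}$ is $l\,(V_0+V_{b'}-V_b+O(l))$. The second factor is smooth, and does not vanish for small $l$, $b$ and $b'$. This gives the smooth lift, transverse to $SM$. At $b=b'=0$ the cell avoids the diagonal for $l>0$, by our choice of $V_0$.

At $b=b'=0$, varying $x$ moves the first point freely. Varying $b'$ moves the second point freely if $l>0$, and moves the direction freely if $l=0$. All three assertions thus hold at the origin. By compactness of $[0,1]\times M$, they hold on a neighbourhood of it.
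\end{proof}

A \emph{choice of perturbation data} is a point $b=(b_1,\dots,b_N)$ of $B^N$. Writing $\psi_i=\psi_{b_i}$, we set
\begin{equation}\label{e:system}
a^b=\sum_it_i\,\psi_i\alpha,\qquad P^b=\Sym\sum_{i\neq j}t_it_j\Big(G_{b_i,b_j}+(\psi_i\times\psi_j)(Q-G_{0,0})\Big).
\end{equation}
The cells $G_{b_i,b_j}$ are regarded as short, and all the others as ordinary. The face $l=1$ of $G_{b_i,b_j}$ cancels with that of $(\psi_i\times\psi_j)G_{0,0}$, and the copies of $\delta$ in $\partial Q$ and $\partial G_{0,0}$ cancel. When $d=3$, the sections in Lemma~\ref{l:subm}(ii) are constant in the framing. Hence $(a^b,P^b)$ is a system.

\subsection{The moduli spaces}
We may replace $Q$ by $Q_0$ in \eqref{e:system}, because of the symmetrization.

\begin{definition}
For a colored graph $\Gamma$, the moduli space $\G_\Gamma(b)$ of \emph{perturbed gradient graphs} is the union of the moduli spaces of the following decorations. A leg of color $i$ carries a cell of $\psi_i\alpha$. An edge with colors $(i,j)$ carries a cell of $G_{b_i,b_j}+(\psi_i\times\psi_j)(Q_0-G_{0,0})$. We write $\#\G_\Gamma(b)\in\mathcal O$ for the weighted count of those of expected dimension $0$.
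\end{definition}

Concretely, a leg is a half-infinite gradient trajectory followed by the flow of $V_{b_i}$. For an edge from $x$ to $y$ with colors $(i,j)$, put $x'=\psi_i^{-1}x$ and $y'=\psi_j^{-1}y$. There are four possibilities.
\begin{enumerate}[label=(\roman*)]
\item The points $x'$ and $y'$ are joined by a gradient trajectory. The edge is then a trajectory of $-\nabla f$ perturbed near its two ends, as for the trees of~\cite{Abo11,MazI}.
\item They lie on a stable and on an unstable manifold, and the edge is weighted by $h$.
\item The point $y'$ lies on an unstable manifold, and $x'$ on a trajectory which leaves a critical point along $+\nabla f$, is displaced by $\chi$, and may then turn back along $-\nabla f$. This case does not occur when $H=0$.
\item The edge comes from $G_{b_i,b_j}$ or $G_{0,0}$. These terms interpolate between the perturbed flow and the nonvanishing field $V_0+V_{b_j}-V_{b_i}$, which the edge follows as it shrinks to a point.
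\end{enumerate}
A colored graph has no automorphism, and $\Sym$ contributes a factor $\frac12$ for each directed edge. The action of $(a^b,P^b)$ is therefore the series $S^b$ of \eqref{e:count}.

\subsection{Transversality and proof of Theorem~\ref{t:qme}}

\begin{lemma}\label{l:generic}
Take the cells $G_{b_i,b_j}$, and the translates by $\psi_i$ and $\psi_i\times\psi_j$ of finitely many given cells. They are in general position for almost every $b\in B^N$. For almost every $(b,\hat b)\in B^N\times B^N$, this remains true if we add the same cells with any of the $b_i$ replaced by $\hat b_i$, and their traces along the segments $[b_i,\hat b_i]$.
\end{lemma}

\begin{proof}
In a decorated graph, distinct legs and edges depend on disjoint sets of parameters. By Lemma~\ref{l:subm}, for every stratum $X'$ of $X$, the map $B^N\times X'\to\Pi$ is then a submersion to the corresponding stratum of $\Pi$. It is thus transverse to every map into this stratum, and we conclude by Sard's theorem. For the traces, we use in addition that $(b_i,\hat b_i)\mapsto(1-\lambda)b_i+\lambda\hat b_i$ is a submersion for every $\lambda\in[0,1]$.
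\end{proof}

Call $b$ \emph{regular} if every moduli space of expected dimension at most $0$ consists of transverse points in the top strata. By Lemma~\ref{l:generic}, almost every $b$ is regular. The spaces $C_n\times X$ are compact. By the implicit function theorem, regularity is therefore an open condition, and the counts are finite and locally constant on the regular set.

To prove an identity between counts at regular parameters, we may thus move the parameters slightly and assume general position. Theorem~\ref{t:qme} now follows from Proposition~\ref{p:main}.\qed

\subsection{Proof of Theorem~\ref{t:inv}}\label{ss:inv}
We show that the gauge class of $S^b$ is independent of each choice in turn.

\emph{The perturbation data.} It suffices to move a single $b_i$ along a segment. Let $\beta$ and $E$ be the traces of the parts of $a^b$ and $P^b$ that are divisible by $t_i$. The traces of the short cells are short, and for $d=3$ their restrictions to $SM$ are pulled back from paths in $S^2$. So $E$ is a kernel. Denoting by primes the objects at the end of the segment, we have $a'-a=\partial\beta$ and
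\[P'-P=\partial E+\Tr\,\partial P=\partial E-\Tr\,\Delta\big(a(1)a(2)\big)=\partial E+\Delta\big(\beta(1)a(2)+a(1)\beta(2)\big).\]
The two systems are homologous, and Lemma~\ref{l:generic} and Proposition~\ref{p:main} apply.

\emph{The Morse data.} The function $f$, the metric, and the choices of $\alpha^-$, $\chi$ and $h$ enter only through the chain propagator. Given two chain propagators, take $(\beta,E)$ from Lemma~\ref{l:unique}. Then $\sum t_i\psi_i\beta$ and $\sum t_it_j(\psi_i\times\psi_j)E$ make the two systems \eqref{e:system} homologous. Choosing $b$ generic, we conclude as before.

\emph{The vector fields.} A regular $b$ remains regular, with the same counts, under a small deformation of $V_0,\dots,V_r$. The gauge class is thus constant along paths of such choices. Every homotopy of framings or of nowhere vanishing fields gives such a path once $V_0$ is rescaled. When $d>3$, two spanning families $V_1,\dots,V_r$ are compared through their union, since a small regular $b$ for either family is also regular for the union.

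Finally, permuting the variables $t_i$ in $S^b$ amounts to permuting the $b_i$. The gauge class of $S^b$ is therefore $\Sy$-invariant, and Proposition~\ref{p:descent} provides $\SM$.\qed

\section{Comparison with Chern--Simons theory}

In this section $K=\C$. We recall the definition of $\SCS$, and then turn counts into integrals by averaging over the perturbations.

\subsection{The Chern--Simons effective action}
A \emph{smooth propagator} is an uncolored pair $(a,P)$ of smooth forms, where $a$ is a closed field of class $e$, and $P$ is a kernel with
\[\partial P=\delta-\Delta\big(a(1)a(2)\big)\]
as currents on $M\times M$. The term $\delta$ fixes the fiber integral of $\eta$. The \emph{Chern--Simons effective action} is the element $\SCS=\log Z$ of $\LL$ given by \eqref{e:Z}. Up to the normalization of $\hbar$, it is the framed version of the configuration space integrals of~\cite{AS94,Kon94,CM10,Iac08}.

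The pair $(ta,t^2P)$ is a system with action $\pol(\SCS)$. By Proposition~\ref{p:main}, $\SCS$ solves the master equation. We include a proof of its independence of the propagator, in the generality that we need.

\begin{lemma}\label{l:smoothunique}
Any two smooth propagators define gauge equivalent solutions to order $m$.
\end{lemma}

\begin{proof}
By Propositions~\ref{p:descent} and~\ref{p:main}, it suffices to find uncolored $(\beta,E)$ satisfying \eqref{e:homol}, since $(t\beta,t^2E)$ then relates the two systems. Choose $\beta$ with $a'-a=\partial\beta$, and define the closed kernel $\Omega$ as in \eqref{e:Omega}. Its restriction to $SM$ is $(\eta'-\eta)c$ plus a pullback from $M$.

The form $\eta'-\eta$ is closed and has zero fiber integral. By the Gysin sequence its class comes from $M$, so it is invariant under the antipodal map. As the form is odd, the class is zero. Thus $\eta'-\eta=\partial\zeta$ with $\zeta$ odd. If $d=3$, we find $\zeta$ directly on $S^2$. Using a cut-off function, extend $\zeta c$ to a kernel $E_1$.

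Now $\Omega-\partial E_1$ lies in the complex of forms on $C_2$ whose restriction to $SM$ is pulled back from $M$. The inclusion of the forms on $M\times M$ into this complex is a quasi-isomorphism, by the five lemma. Indeed, both complexes surject onto the forms on the diagonal, and both kernels compute the compactly supported cohomology of its complement. Hence $\Omega-\partial E_1$ has a class in $H\otimes H$. We kill this class by adding a closed field to $\beta$, as in Lemma~\ref{l:unique}. Then $\Omega-\partial E_1=\partial E_2$, and we take $E=E_1+\Sym E_2$.
\end{proof}

\subsection{Averaging}
Let $\mu_1,\dots,\mu_N$ be smooth probability measures with compact support in $B$, and let $\boldsymbol\mu$ be their product. Regard $a^b$ and $P^b$ as currents. This is legitimate because a thin cell defines the zero current. Let $a^{\boldsymbol\mu}$ and $P^{\boldsymbol\mu}$ be their averages over $b$.

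\begin{proposition}\label{p:average}
The pair $(a^{\boldsymbol\mu},P^{\boldsymbol\mu})$ is a system of smooth forms, and its action is $\int S^b\,d\boldsymbol\mu(b)$.
\end{proposition}

\begin{proof}
The average of a family of cells is the push-forward of the measure along a map from $B\times X$ or $B^2\times X$. This map is proper on the support of the measure, and by Lemma~\ref{l:subm} it is a submersion on every stratum. It is thus locally a projection, and the push-forward is a fiber integral. For an ordinary cell we get a smooth form on $M$ or on $M\times M$.

For a short cell, the face $l=0$ is the transverse preimage of $SM$. We get a form on $C_2$ which is smooth up to the boundary, and whose restriction to $SM$ is the average of this face. This proves \eqref{e:bdry}, including the framing condition. The equations of a system pass to the averages, because distinct colors are averaged independently.

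Consider now a decorated graph of expected dimension $0$. Let $\mathcal Z\subset B^N\times C_n\times X$ be the union of its moduli spaces over all $b$, restricted to the top strata. It is a manifold of the same dimension as $B^N$. Integrate over $\mathcal Z$ the pullback of $\boldsymbol\mu$, multiplied by the weight. This integral converges absolutely: in the local models above, the fiber integral of the absolute value is a bounded density on the compact space $C_n$.

Fiber integration commutes with pullback, so pushing forward to $C_n$ gives the Feynman integral of the averaged forms. Pushing forward to $B^N$ gives the integral of the count, by the change of variables formula. We conclude by summing over connected graphs.
\end{proof}

\subsection{Proof of Theorem~\ref{t:cs}}
First take all the $\mu_i$ equal to one measure $\mu$. The averaged system then has the form $(ta,t^2P)$. The pair $(a,P)$ is a smooth propagator: regarded in $M\times M$, the short cell contributes the term $\delta$ to $\partial P$. Proposition~\ref{p:average} gives
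\[\pol(\SCS)=\int S^b\,d\mu(b_1)\cdots d\mu(b_N),\]
which is the second assertion.

Next fix a regular $b$. Choose each $\mu_i$ supported so close to $b_i$ that the counts are constant on the support of $\boldsymbol\mu$. By Proposition~\ref{p:average}, the smooth system $(a^{\boldsymbol\mu},P^{\boldsymbol\mu})$ has action exactly $S^b$.

We now replace the $\mu_i$ by $\mu$, one at a time. In subsection~\ref{ss:inv} we constructed a homology $(\beta,E)$ for each segment $[b_i,\hat b_i]$. Average it, drawing $b_i$ from $\mu_i$, drawing $\hat b_i$ from $\mu$, and drawing the other parameters from their current measures. The relevant maps are again submersions on every stratum, as in Lemma~\ref{l:generic}. The averages are therefore a smooth field and a smooth kernel, and they satisfy \eqref{e:homol}.

By Proposition~\ref{p:main}, $S^b$ is thus gauge equivalent to $\pol(\SCS)$ for the propagator $(a,P)$. Proposition~\ref{p:descent} shows that $\SM$ is gauge equivalent to $\SCS$ to order $m$. Lemma~\ref{l:smoothunique} extends this to every propagator.\qed

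\part{Further developments}\label{p:fur}

\section{Passing to infinite order}

\begin{corollary}
Let $K$ be a field of characteristic $0$. The counts of gradient graphs determine a solution $\SM\in\LL$, unique up to gauge equivalence. If $K=\C$, it is gauge equivalent to $\SCS$.
\end{corollary}

\begin{proof}
Setting three of the variables $t_i$ to zero turns the count for $m+1$ into the count for $m$. The gauge classes of Theorem~\ref{t:inv} are therefore compatible. Gauge transformations lift from one order to the next, so we can choose compatible representatives.

It remains to see that two solutions $S$ and $S'$ which are equivalent to every finite order are equivalent. The transformations to order $m$ that carry $S$ to $S'$ form a torsor under $\exp(\ker D_S)$. The images of these groups in a fixed order are the exponentials of a decreasing sequence of finite-dimensional vector spaces, so they stabilize. The torsors thus satisfy the Mittag-Leffler condition, and their limit is not empty.
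\end{proof}

When $H=0$ the gauge group is trivial, and Theorem~\ref{t:cs} is an equality of numbers. For $d=3$ and $N=6\ell-6$, it says that for every regular $b$ the $\ell$-loop Chern--Simons invariant is
\[\frac1{2^{3\ell-3}\,(6\ell-6)!}\sum_\Gamma\#\G_\Gamma(b),\]
the sum running over the connected graphs without legs that use all $N$ colors.

\section{Integral forms and congruences}

Since $H$ is free, the construction of $S^b$ commutes with every change of rings $K\to K'$. By uniqueness, so does the gauge class of $\SM$. Together with Theorems~\ref{t:inv} and~\ref{t:cs}, this gives the following.

\begin{corollary}
Let $K\subset\C$ be a subring in which $(3m)!$ is invertible. Let $\g$ be defined over $K$, with $H^*(M;\g)$ free. To order $m$, the Chern--Simons effective action of $\g\otimes\C$ is gauge equivalent to the solution $\SM$, which has coefficients in $K$. For every ideal $J\subset K$, the gauge class of $\SM$ modulo $J$ depends on $\g$ only through $\g/J\g$.
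\end{corollary}

For example, take the trivial $\mathfrak{gl}_k$-connection with the trace pairing. To order $m$, the Chern--Simons action can be chosen with rational coefficients whose denominators involve only the primes at most $3m$ and the torsion primes of $H_*(M;\mathbb Z)$. At a torsion prime $p>3m$, Theorem~\ref{t:inv} still defines an invariant over $\mathbb F_p$. It is a function on a larger space than the rational cohomology, so it is not the reduction of the Chern--Simons action.

\section{Two problems}

\paragraph{\textbf{Problem 1.}} We have not computed the loop terms in positive characteristic in any example. Do they distinguish homotopy equivalent manifolds which the terms in characteristic $0$ do not?

\medskip
\paragraph{\textbf{Problem 2.}} The tree-level structure of~\cite{MazI} is defined over $\mathbb Z$ and in every dimension. We have used odd dimension for the field $V_0$ and for the reflections, and we have inverted $(3m)!$ to symmetrize. What replaces the master equation at small primes, and in even dimension when the Euler characteristic is not zero?

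\end{document}
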